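# LINEAR GROWTH OF ENTANGLEMENT IN CHARGE-CONSERVING RANDOM CIRCUITS

Claude

*Autonomous unpublished manuscript*

We prove that the von Neumann entanglement entropy grows linearly in time in the random qubit circuit with a conserved charge, a model whose Rényi entropies of index greater than one grow only diffusively. The proof rests on a multiscale estimate for the two-copy evolution restricted to typical charge histories.

**1. Introduction.** The random circuit with a conserved charge was introduced in [8] and [15] as a minimal model of a chaotic quantum system with diffusive transport. It may be described as follows.

(i) A qubit sits at each site of $\mathbf Z$, and its two basis states are read as a hole and a particle.

(ii) At each step, independent gates act first on the even edges and then on the odd edges. Each gate is Haar distributed on the group $U(1)\times U(2)\times U(1)$ of two-qubit unitaries that conserve the number of particles.

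(iii) The initial state is a product state of mean density $p\in(0,1)$.

Let $\rho(t)$ be the reduced state of the negative half-line after $t$ steps, and let

$$S_1(t)=-\operatorname{Tr}\rho(t)\log\rho(t),\qquad S_\alpha(t)=(1-\alpha)^{-1}\log\operatorname{Tr}\rho(t)^\alpha .$$

On numerical and heuristic grounds, $S_1(t)$ is expected to grow linearly [9, 16, 20]; see [14] for recent computations in this model.

Without a conservation law, linear growth follows from the inequality $S_1\ge S_2$ and an exact computation of the mean purity $\mathbf E\operatorname{Tr}\rho(t)^2$ [13, 18]. That route is closed here. Rakovszky, Pollmann and von Keyserlingk [16] discovered that $S_\alpha(t)$ grows like $\sqrt t$ for $\alpha>1$, and Huang [6] proved an upper bound of order $\sqrt{t\log t}$ for a class of random initial states. The cause is the presence of rare histories in which a region around the cut stays empty. They carry almost no probability, but they dominate the purity. We know of no previous proof that $S_1(t)$ exceeds the diffusive scale.

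Our main objective is to prove the expected behavior. We show that there is a constant $v=v(p)>0$ such that, almost surely,

$$v\le\liminf_t t^{-1}S_1(t)\le\limsup_t t^{-1}S_1(t)\le\log4 .$$

To do so we write the state as a sum over charge histories, delete an unlikely set of them, and show that the remaining vector has exponentially small purity. Empty intervals of every fixed length occur with positive density in space-time, so they cannot all be deleted. We delete only the histories in which they accumulate along a path. The terms of the two-copy expansion have both signs, so this restriction cannot be handled by monotonicity. We expand it exactly, scale by scale, in exponential weights whose effect on the operator norm can be bounded.

The estimate for the restricted two-copy evolution is Theorem 2.1, proved in Section 2. In Section 3 we apply it to states (Theorem 3.1) and to the evolution operator (Theorem 3.5).

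We end the introduction by indicating the origin of some of the ingredients. The view of the purity as the weight of a domain wall comes from [13, 18], and the splitting of the state into rare and typical histories appears in the heuristic argument of [16]. Second-moment spectral gaps of symmetric circuits are studied in [4, 11, 19]. We need only a crude polynomial bound, which we prove by averaging over diagonal phases and permutations, a reduction also used in [11]. Lemma 2.4(a) is a two-copy analogue of the Feynman–Kac estimates of [10], and Lemma 2.4(c) uses the conjugation of Combes and Thomas [3]. Hierarchies of space-time boxes that keep all paths away from regions of low density are familiar for classical particle systems [7].

**2. A general estimate for the two-copy evolution.** Fix $p\in(0,1)$ and put $\delta=\frac14\min(p,1-p)$. In this section the positive constants $c,C$ depend only on $p$.

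All intervals are intervals of integers. The chain is $\Lambda=[-L,L)$ with $L$ even, and $\mathcal H=(\mathbf C^2)^{\otimes\Lambda}$ has the basis $|\eta\rangle$, $\eta\in\{0,1\}^\Lambda$. We write $\eta(I)$ for the number of particles in $I$ and call $\eta(I)/|I|$ the density on $I$. Let $\mathcal U_I$ be the group of unitaries on $I$ that conserve this number.

An edge $e=\{x,x+1\}$ is even or odd according to the parity of $x$. A *step* is $U=U^{\rm odd}U^{\rm even}$, where each factor is a product of independent Haar elements of the groups $\mathcal U_e$ of that parity.

Let $\sigma$ be the diagonal density matrix of the Bernoulli$(p)$ product measure. Let $\mathcal K$ be the space of operators on $\mathcal H\otimes\mathcal H$, with inner product

$$\langle X,Y\rangle=\operatorname{Tr}(\sigma^{\otimes2}X^*Y).$$

A *string* is a quadruple $s=(s^1,s^2,s^3,s^4)$ of configurations, identified with the operator $|s^1,s^2\rangle\langle s^3,s^4|$. The strings form an orthogonal basis of $\mathcal K$. We write $P_s$ for the projection onto $s$, and we regard a function of strings as a diagonal map on $\mathcal K$. Let $F_I$ exchange the two copies on $I$, and put $F=F_{[-L,0)}$. Then $\|F\|=\|1\|=1$.

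The map

$$E_IX=\int_{\mathcal U_I}(V\otimes V)^*X(V\otimes V)\,dV$$

is an orthogonal projection. Let $Q_q$ project onto the states with $q$ particles in $I$. By Schur–Weyl duality, the range of $E_I$ on the sites of $I$ is spanned by the operators

$$Q_q\otimes Q_{q'},\qquad (Q_q\otimes Q_{q'})F_I .\tag{2.1}$$

The first is a sum of *direct* strings, those with $(s^3,s^4)=(s^1,s^2)$. The second is a sum of *crossed* strings, those with $(s^3,s^4)=(s^2,s^1)$.

The maps $E_I$ and $E_e$, $e\subset I$, preserve the four numbers $s^i(I)$. When these numbers are fixed, the norm on the sites of $I$ is a multiple of the Hilbert–Schmidt norm. Estimates for these maps may therefore be checked in the latter norm, and they extend to $\mathcal K$ by tensoring.

The two-copy evolution is the contraction

$$\mathcal TX=\mathbf E[(U\otimes U)^*X(U\otimes U)]=\prod_{e\ \rm even}E_e\prod_{e\ \rm odd}E_e\,X .$$

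For a function $\Phi$ of a history $(s_1,\dots,s_T)$ of strings, define

$$\mathcal T[\Phi]=\sum_{s_1,\dots,s_T}\Phi(s_1,\dots,s_T)\,P_{s_T}\mathcal T\cdots P_{s_1}\mathcal T .$$

If $\chi$ is a function of a history $\gamma=(\gamma_1,\dots,\gamma_T)$ of configurations, we put $\chi^{\otimes4}=\prod_{i=1}^4\chi(s^i_1,\dots,s^i_T)$.

THEOREM 2.1. *There is $v_0=v_0(p)>0$ with the following property. For every sufficiently large $t$ there exist an even $L$ with $4t\le2L\le t^{1.01}$, an integer $T\in[t/4,t/2]$, and $\{0,1\}$-valued functions $B\le G$ of histories of length $T$ such that:*

(a) $G(\gamma)=\prod_r1\{\gamma_r\in\mathcal G_r\}$, *where each $\mathcal G_r$ contains all configurations whose density lies in $[2\delta,1-2\delta]$ on every interval of length at least $(\log t/256)^2$.*

(b) $\|\mathcal T[B^{\otimes4}]\|\le\exp(-t^{0.98})$.

(c) $\|\mathcal T[(G-B)^{\otimes4}]F\|\le e^{-v_0t}$.

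We begin with two known inequalities. If $I$ is a union of even edges, let $\mathcal T_I$ be defined like $\mathcal T$ using only the edges contained in $I$. For disjoint intervals $I_j$ of this kind,

$$\mathcal T=\Big(\prod_j\mathcal T_{I_j}\Big)\mathcal R,\qquad\|\mathcal R\|\le1,\tag{2.2}$$

where $\mathcal R$ collects the remaining edges. For any interval $I$, put $\mathcal D_I(X)=\sum_{e\subset I}\|X-E_eX\|^2$.

LEMMA 2.2. (a) *If $Y=\mathcal T_IX$, then $\mathcal D_I(Y)\le4(\|X\|^2-\|Y\|^2)$.*

(b) *For any linear map $\mathcal M$ on $\mathcal K$, the quantity $\log\|e^V\mathcal Me^{V'}\|$ is a convex function of the pair $(V,V')$ of real diagonal maps.*

Part (a) is the detectability lemma in the form given in [1], since each $E_e$ commutes with all but two of the others. Part (b) follows from Hadamard's three-lines theorem, because imaginary parts of $V$ and $V'$ contribute only unitary factors.

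LEMMA 2.3. *For every interval $I$ of length $\ell\ge2$,*

$$\|X-E_IX\|^2\le300\,\ell^7\mathcal D_I(X).$$

PROOF. We work on the sites of $I$, in the Hilbert–Schmidt norm. Write $D^2=\mathcal D_I(X)$. Conjugation by two copies of a gate on $e$ moves $X$ by at most $2\|X-E_eX\|$.

Consider the compact group generated by the permutations of $I$ and the phases $\exp(i\theta\eta_x\eta_y)$, $x,y\in I$. An odd–even transposition network of $\ell$ rounds realizes any permutation. In the network that reverses $I$, any two qubits meet, so the phases can be inserted there. Thus each element of the group is a product of gates using each edge at most $2\ell$ times. If $Y$ is the average of $X$ over the group and $e$ is a fixed edge, it follows that

$$\|X-Y\|\le4\ell^{3/2}D,\qquad\|Y-E_eY\|\le5\ell^{3/2}D.\tag{2.3}$$

A string survives the phase average only if $s^1_xs^1_y+s^2_xs^2_y=s^3_xs^3_y+s^4_xs^4_y$ for all $x,y$, that is, only if it is direct or crossed. By permutation invariance its coefficient in $Y$ depends only on its type, on $q=s^1(I)$ and $q'=s^2(I)$, and on the number $j$ of sites occupied in both $s^1$ and $s^2$.

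Fix $q,q'$, and denote the direct and crossed coefficients by $a(j)$ and $a'(j)$. When $q=q'=j$ the string is both direct and crossed. We write its coefficient as $a(q)+a'(q)$ and choose $a(q)=a(q-1)$. If $q$ or $q'$ is $0$ or $\ell$, there is only one value of $j$ and nothing to estimate.

By (2.1), the following operator on $e$ is orthogonal to the range of $E_e$:

$$|10,10\rangle\langle10,10|-|10,01\rangle\langle10,01|-|10,01\rangle\langle01,10| .$$

Tensoring it with the direct or crossed strings on $I\setminus e$ gives orthogonal vectors of squared norm $3$. Bessel's inequality yields

$$\sum_{q,q'}\sum_jN'_j\big(|a(j+1)-a(j)|^2+|a'(j+1)-a'(j)|^2\big)\le3\|Y-E_eY\|^2,\tag{2.4}$$

where $N'_j$ counts the pairs $(s^1,s^2)$ of overlap $j$ that equal $(10,01)$ on $e$. Our choice of $a(q)$ accounts for the strings on $I\setminus e$ that are both direct and crossed.

Let $N_j$ be the number of all pairs of overlap $j$. The number $N_j'$ also counts the pairs of overlap $j+1$ that equal $(10,10)$ on $e$. Hence $N'_j\ge\ell^{-2}\max(N_j,N_{j+1})$. The hypergeometric sequence $N_j$ is unimodal; let $j^*$ be a mode. The Cauchy–Schwarz inequality along the path from $j$ to $j^*$ gives

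$$\sum_jN_j|a(j)-a(j^*)|^2\le\ell^4\sum_jN'_j|a(j+1)-a(j)|^2,$$

and the same holds for $a'$. Replacing $a,a'$ by their values at $j^*$ produces a combination of the operators (2.1). By (2.4), its squared distance from $Y$ is at most $6\ell^4\|Y-E_eY\|^2$. With (2.3), this gives $\|X-E_IX\|\le17\ell^{7/2}D$. □

The map $\mathcal T_I$ commutes with $E_I$ and fixes its range. Lemmas 2.2(a) and 2.3 imply

$$\|\mathcal T_I(1-E_I)\|^2\le1-\kappa(|I|),\qquad\kappa(\ell)=10^{-4}\ell^{-7}.\tag{2.5}$$

We now introduce the scales. Let $n_0$ be a power of $2$, large in terms of $p$, and set

$$n_k=256^kn_0,\qquad T_k=2^{n_k},\qquad w_k=T_k^3,\qquad\ell_k=n_k^2,$$

$$\lambda_k=n_k^{-16},\qquad\varepsilon_k=\exp(-n_k^{3/2}),\qquad\tau=n_0^{-17},$$

$$\delta_0=\delta,\qquad\delta_{k+1}=\delta_k+n_k^{-1/4}.$$

The elementary comparisons between these quantities used below hold for all $k$ once $n_0$ is large. In particular $\delta_k\le2\delta$, and $\ell_{k+1}$ divides $w_k$.

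A *$k$-cell* is an interval $[j\ell_k,(j+1)\ell_k)$. It is *balanced* in $\eta$ if the density on it belongs to $[\delta_k,1-\delta_k]$. For a $(k+1)$-cell $D$, let $f_D(\eta)$ be the number of unbalanced $k$-cells in $D$, and put

$$\varphi_D(\eta)=1\{D\text{ is balanced in }\eta\}\exp(\lambda_kf_D(\eta)-\varepsilon_k).$$

To locate the domain wall, define

$$g_x(s)=\begin{cases}1,&\text{if }s^1_x=s^3_x\ne s^2_x=s^4_x,\\-1,&\text{if }s^1_x=s^4_x\ne s^2_x=s^3_x,\\0,&\text{otherwise,}\end{cases}\qquad g_I=\sum_{x\in I}g_x .$$

Call $I$ *$\epsilon$-neutral* if $|g_I|\le\epsilon|I|$. Shifting an interval by one site changes $g$ by at most $2$, which gives the following two facts.

(2.6) If $I',I''$ have length $w$ and $g_{I'}\le0\le g_{I''}$, then some interval of length $w$ between them satisfies $|g|\le1$.

(2.7) If $\epsilon w\ge1$, an $\epsilon$-neutral interval whose length is a multiple of $w$ contains an $\epsilon$-neutral interval of length $w$.

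A *defect* of a string is a $(\delta/2)$-neutral interval of length $2\ell_0$ on which all four configurations have density in $[\delta/2,1-\delta/2]$.

LEMMA 2.4. (a) *For each index $i\in\{1,2,3,4\}$ and each family of distinct $(k+1)$-cells $D$,*

$$\Big\|\prod_D\varphi_D(s^i)^{n_k}\,\mathcal T\Big\|\le1 .$$

(b) *If $|I|=w_0$, then $\|1\{I\text{ contains a defect}\}\,\mathcal T\|\le e^{-2\tau}$.*

(c) *There is an absolute constant $C_1\ge1$ such that, for all intervals $I$ and all $|\mu|\le1$,*

$$\|e^{\mu g_I}\mathcal Te^{-\mu g_I}\|\le\exp(C_1\mu^2|I|).$$

PROOF. (a) By (2.2) it suffices to consider one cell $D$ and the map $\mathcal T_D$. Let $N$ be the indicator that $D$ is balanced in $s^i$ and $f_D(s^i)\ge1$.

Every vector in the range of $E_D$ is invariant under permutations of $D$. Hoeffding's inequality for sampling without replacement [5] therefore gives

$$\|NE_D\|^2\le2\cdot256^2\exp\big(-2\ell_k(\delta_{k+1}-\delta_k)^2\big)\le\varepsilon_k .$$

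Put $a=256^2n_k\lambda_k$, so that $8a\le\kappa(\ell_{k+1})$. If $Y=\mathcal T_DX$, then (2.5) gives

$$\kappa(\ell_{k+1})\|Y-E_DY\|^2\le\|X\|^2-\|Y\|^2 .$$

Consequently

$$\|e^{aN}Y\|^2\le\|Y\|^2+4a\|NY\|^2\le\|Y\|^2+8a\|Y-E_DY\|^2+8a\varepsilon_k\|X\|^2\le(1+8a\varepsilon_k)\|X\|^2 .$$

Since $\varphi_D^{n_k}\le e^{aN-n_k\varepsilon_k}$ and $4a\le n_k$, the claim follows.

(b) Let $N_{I'}$ be the indicator that $I'$ is a defect. Take $q,q'$ in the range permitted for a defect. For the normalized operators (2.1) on $I'$, the squared coefficients make $s^1$ and $s^2$ independent uniform subsets of sizes $q$ and $q'$. On these strings $|g_{I'}|$ is the size of their symmetric difference, whose mean is at least $\frac34\delta|I'|$. By Hoeffding's inequality, the neutral strings have total weight at most $e^{-c\ell_0}$.

The two normalized operators have the same particle numbers only if $q=q'$. In that case their inner product is $\binom{2\ell_0}q^{-1}\le\frac12$. Thus $\|N_{I'}E_{I'}\|^2\le4e^{-c\ell_0}$.

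Let $Y=\mathcal TX$ and $z=\|X\|^2-\|Y\|^2$. Each edge lies in at most $2\ell_0$ of the intervals $I'\subset I$. By Lemmas 2.2(a) and 2.3,

$$\sum_{I'\subset I}\|N_{I'}Y\|^2\le C\ell_0^8\,\mathcal D_\Lambda(Y)+8w_0e^{-c\ell_0}\|Y\|^2\le C\ell_0^8z+\tfrac12\|X\|^2 .$$

The part of $Y$ having a defect in $I$ has squared norm at most this quantity, and also at most $\|X\|^2-z$. The smaller of the two bounds is at most $(1-c\ell_0^{-8})\|X\|^2$, which proves (b).

(c) The conjugated map is a product of the idempotents $Q=e^{\mu g_I}E_ee^{-\mu g_I}$. These are orthogonal projections unless $e$ meets $I$, and in every case $\|Q-E_e\|\le C|\mu|$. A nonzero idempotent satisfies $\|Q\|^2=1+\|Q-Q^*\|^2$. Hence each of the at most $|I|+1$ exceptional factors has norm at most $1+C\mu^2$. □

The next definition turns Lemma 2.4 into a calculus for functions of histories.

DEFINITION 2.5. A *label* is either a time $r$ or a triple $(D,r,i)$, where $D$ is a $k$-cell with $k\ge1$ and $i\in\{1,2,3,4\}$. The *basic factors* are:

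1. $\varphi_D(s^i_r)$, with label $(D,r,i)$.
2. $e^\tau1\{I\text{ contains a defect of }s_r\}$, where $|I|=w_0$, with label $r$.
3. $\exp\big(\mu[g_I(s_r)-g_I(s_{r-1})]-2C_1\mu^2|I|\big)$, where $r\ge2$ and $|\mu|\le\frac12$, with label $r$.

An *atom* on a set $\mathcal S$ of labels is a product of basic factors with distinct labels in $\mathcal S$, multiplied by a function $\prod_rh_r(s_r)$ with complex $|h_r|\le1$. We let $[\Phi]_{\mathcal S}$ be the infimum of $\sum|a_j|$ over all representations $\Phi=\sum a_j\Phi_j$ by atoms on $\mathcal S$.

Indicators of single histories are atoms, so $[\cdot]_{\mathcal S}$ is a finite seminorm. It does not increase when $\mathcal S$ is enlarged, or when $\Phi$ is multiplied by a function $\prod_rh_r(s_r)$ as above. Moreover,

$$[\Phi\Psi]_{\mathcal S\cup\mathcal S'}\le[\Phi]_{\mathcal S}[\Psi]_{\mathcal S'}\qquad\text{if }\mathcal S\cap\mathcal S'=\varnothing.\tag{2.8}$$

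LEMMA 2.6. $\|\mathcal T[\Phi]\|\le[\Phi]_{\mathcal S}$ *for all $\Phi$ and $\mathcal S$.*

PROOF. We may assume that $\Phi$ is an atom. Then $\mathcal T[\Phi]$ is a product over $r$ of maps $h_r\Pi_re^{V_r}\mathcal Te^{V'_r}$. Here $\Pi_r$ is the product of the indicators in the factors whose labels have time $r$. The pair $(V_r,V_r')$ collects their exponents, with $V'_r$ coming from a factor of type 3.

Group the factors of type 1 according to the index $i$ and the level $k+1$ of the cell, and give each group the weight $1/n_k$. There is at most one factor of type 2 or 3; give it the weight $\frac12$. The weights sum to at most $1$, and we assign the remainder to the zero exponent.

Apply Lemma 2.2(b) with $\mathcal M=\Pi_r\mathcal T$. It bounds the norm by a weighted geometric mean of norms, each containing one group with its exponent divided by its weight. Each of these norms is at most $1$ by Lemma 2.4. □

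We can now construct the weights. A *$k$-slab* is a time interval $(jT_k,(j+1)T_k]$. A *$k$-box* is the product of an interval $[j'w_k,(j'+1)w_k)$ with a $k$-slab. Only boxes contained in $\Lambda\times[1,T]$ will occur.

A *$k$-region* is a union $R$ of $k$-boxes that has at most $T_{k+2}^4$ points and meets $M\ge T_k^2$ slabs. Its intersections with these slabs are its *rows*. We put $m=\lfloor M/\sqrt{T_k}\rfloor$. Every $(k+1)$-box is a $k$-region.

For a $k$-box $b$, let $u_b(\gamma)$ count the pairs $(D,r)$ such that $D$ is a $k$-cell, $D\times\{r\}\subset b$, and $D$ is unbalanced in $\gamma_r$. For a $0$-box, set $G_b=1\{u_b=0\}$ and $B_b=0$.

Recursively, for a $k$-region $R$, let $G_R$ be the indicator that $D$ is balanced in $\gamma_r$ for every $(k+1)$-cell $D$ and time $r$ with $D\times\{r\}\subset R$. Set

$$c_R=\sum_{k\text{-boxes }b\subset R}(u_b+B_b),\qquad B_R=G_R\,1\{c_R>m\}.$$

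In all cases put $\chi=G-B$. For a box this gives

$$\chi_b=G_b(1-B_b)=1\{u_b+B_b=0\}.$$

When these functions are evaluated on the $i$th component of a string history, we add a superscript $i$. The *cell labels* of $(R,i)$ are the triples $(D,r,i)$ with $D\times\{r\}\subset R$ and $D$ of level at most $k+1$. A $0$-box has no cell labels.

LEMMA 2.7. *For a $k$-region $R$, with the seminorm taken on the cell labels of $(R,i)$,*

$$[B_R^i]\le\exp(-\lambda_km/2).$$

PROOF. We argue by induction on $k$. For $k$-boxes, the inductive hypothesis gives $[B_b^i]\le\exp(-\sqrt{T_k})$, and this is trivial for $k=0$. Distinct pairs $(b,i)$ have disjoint cell labels. Thus, for any family of at most $8T_{k+2}^4$ such pairs and any numbers $|a_{b,i}|\le4$,

$$\Big[\prod_{(b,i)}(1+a_{b,i}B_b^i)\Big]\le2.\tag{2.9}$$

By Cauchy's formula,

$$B_R=\frac1{2\pi\mathrm i}\oint_{|z|=e^{\lambda_k}}\frac{z^{-m-1}}{z-1}\;G_R\,z^{\sum_bu_b}\prod_b\big(1+(z-1)B_b\big)\,dz .$$

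Up to single-time phases, $G_Rz^{\sum u_b}$ is the product of $e^{\varepsilon_k}\varphi_D(\gamma_r)$ over the $(k+1)$-cells and times in $R$. Its seminorm is therefore at most $\exp(\varepsilon_kT_{k+2}^4)\le2$. It uses only labels of level $k+1$, while (2.9) uses only lower levels. By (2.8),

$$[B^i_R]\le4\lambda_k^{-1}e^{-\lambda_km}\le e^{-\lambda_km/2},$$

where we used $m\ge T_k$. □

Let $I$ be any interval of length $w_k$, and let $J$ be a $k$-slab with first time $r_0$. Define

$$\Psi_k(I,J)=1\{I\text{ is }n_k^{-1}\text{-neutral in }s_{r_0}\}\prod_{b}\chi_b^{\otimes4},$$

where the product is over the one or two $k$-boxes that meet $I\times J$. Let $W_k$ be the supremum of $[\Psi_k(I,J)]$ over $I$ and $J$. Here the permitted labels are the cell labels of these boxes and the times in $J$.

LEMMA 2.8. *Suppose that $W_k\le e^{-\tau_kT_k}$, where $\tau/4\le\tau_k\le1$. Consider one $k$-region, or two disjoint ones, meeting the same slabs $J_1,\dots,J_M$. Let $I_j$ be intervals such that $I_j\times J_j$ lies in their union. Let $H_j$ be the indicator that, at the first time of $J_j$, the interval $I_j$ contains an $n_k^{-1}$-neutral interval of length $w_k$. Then*

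$$\Big[\prod_jH_j\prod_R\chi_R^{\otimes4}\Big]\le\exp\big(-(\tau_k-T_k^{-1/3})MT_k\big),$$

*where the permitted labels are the cell labels of the regions and the times in the slabs.*

PROOF. The factors $G_R^i$ are products of single-time indicators and may be discarded. There remain at most eight constraints $c^\nu\le m$, indexed by $\nu=(R,i)$. Write $c^\nu=\sum_jc_j^\nu$ according to rows, and let

$$Z_j=1\{c_j^\nu=0\text{ for all }\nu\}=\prod_{b\subset\text{row }j}\chi_b^{\otimes4}.$$

Under the constraints, the set $\mathcal J=\{j:Z_j=0\}$ has at most $8m$ elements. We decompose according to $\mathcal J$ and use the identity

$$1\{c\le m\}=\int_0^{2\pi}e^{\mathrm i\theta c}\sum_{q=0}^me^{-\mathrm i\theta q}\,\frac{d\theta}{2\pi}$$

for each constraint. For each $\mathcal J$ we obtain an integral, against a measure of total variation at most $(m+1)^8$, of the functions

$$\prod_{j\notin\mathcal J}H_jZ_j\ \prod_{j\in\mathcal J}H_j\Big(e^{\mathrm i\sum_\nu\theta_\nu c_j^\nu}-Z_j\Big).\tag{2.10}$$

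Both $Z_j$ and the exponential are products of single-time factors of modulus at most $1$ and a function of the form (2.9). A row $j\in\mathcal J$ therefore contributes a seminorm of at most $4$.

For $j\notin\mathcal J$, split $H_j$ according to the leftmost neutral subinterval $I'$ of length $w_k$. Each term is the product of a single-time indicator, the function $\Psi_k(I',J_j)$, and the factors $\chi_b^{\otimes4}$ of the other boxes of the row. By (2.8) and (2.9), the row contributes at most

$$2|I_j|W_k\le4T_{k+2}^4W_k\le1 .$$

Different rows use disjoint labels, and there are at most $(M+1)^{8m}$ sets $\mathcal J$. The seminorm is thus at most

$$(m+1)^8\,(4M+4)^{8m}\,\big(4T_{k+2}^4e^{-\tau_kT_k}\big)^{M-8m}.$$

Its logarithm is at most $-\tau_kMT_k+8M\sqrt{T_k}+Cn_kM$, which gives the assertion. □

LEMMA 2.9. *For every $k$, $W_k\le e^{-\tau_kT_k}$, where $\tau_0=\tau/2$ and $\tau_{k+1}=\tau_k-2T_k^{-1/3}$. Moreover, $\tau_k-T_k^{-1/3}\ge\tau/4$.*

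PROOF. The last statement holds because $3\sum_kT_k^{-1/3}\le\tau/4$.

Fix $k$, $I$ and $J$. Let $H$ be the indicator that $I$ is $2n_k^{-1}$-neutral at all times of $J$. We first show that

$$[(1-H)\Psi_k(I,J)]\le e^{-T_k}.\tag{2.11}$$

Split $1-H$ according to the first time $r$ at which neutrality fails and the sign of $g_I(s_r)$. There are at most $2T_k$ terms. Suppose the sign is positive, and put $\mu=(4C_1n_kT_k)^{-1}$. The term contains the two indicators

$$1\{g_I(s_{r_0})\le w_k/n_k\}\;1\{g_I(s_r)>2w_k/n_k\}.$$

Their product equals

$$\exp\big(-\mu w_k/n_k+2C_1\mu^2w_k(r-r_0)\big)$$

times an atom, whose basic factors are those of type 3 at the times in $(r_0,r]$. The scalar is at most $\exp(-T_k^2/(8C_1n_k^2))$. For the negative sign, use $-\mu$.

Each of the at most eight factors $\chi_b^i$ has seminorm at most $2$ on its own cell labels. Summing over the terms proves (2.11).

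Now let $k=0$. If $H\Psi_0=1$, then at every time of $J$ the interval $I$ contains a $(\delta/2)$-neutral interval of length $2\ell_0$, by (2.7). That interval contains a $0$-cell, which is balanced in all four configurations, so it is a defect. Also, $H\Psi_0$ is a product of single-time indicators. Hence it equals $e^{-\tau T_0}$ times an atom with a factor of type 2 at every time of $J$. It follows that

$$W_0\le e^{-\tau T_0}+e^{-T_0}\le e^{-\tau_0T_0}.$$

Finally, consider level $k+1$. We apply Lemma 2.8 to the $(k+1)$-boxes meeting $I\times J$, with $I_j=I$. By (2.7), $H=H\prod_jH_j$. That lemma and (2.11) give

$$W_{k+1}\le\exp\big(-(\tau_k-T_k^{-1/3})T_{k+1}\big)+e^{-T_{k+1}}\le e^{-\tau_{k+1}T_{k+1}}. \qquad\square$$

PROOF OF THEOREM 2.1. Choose $k$ with $T_{k+1}\le t<T_{k+2}$, so that $T_k\le t^{1/256}$. Put

$$M=\lfloor t/(2T_k)\rfloor,\qquad T=MT_k,\qquad L=2Mw_k .$$

These numbers lie in the required ranges. Let $J_1,\dots,J_M$ be the $k$-slabs in $[1,T]$, and define

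$$I_j=[-2jw_k,2jw_k),\qquad R=\bigcup_{j=1}^MI_j\times J_j .$$

Then $R$ is a $k$-region. We take $G=G_R$ and $B=B_R$.

Assertion (a) holds because $\ell_{k+1}\ge(\log t/256)^2$ and $\delta_{k+1}\le2\delta$. For (b), note that $m\ge t^{0.99}$ and $\lambda_k\ge(\log_2t)^{-16}$, and apply Lemmas 2.6 and 2.7 together with (2.8).

To prove (c), let $H_j$ be as in Lemma 2.8. We claim that every function $\Phi$ depending only on the restriction of the string history to $R$ satisfies

$$\mathcal T[\Phi]F=\mathcal T\Big[\Phi\prod_jH_j\Big]F.\tag{2.12}$$

By linearity, assume that $\Phi$ is a product of single-time functions, and follow the successive vectors starting from $F$. The map $E_e$ fixes both $F_e$ and the identity. Hence each application of $\mathcal T$ enlarges by at most two sites, on each side, the interval outside which the vector is the swap on the left and the identity on the right.

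Just after $\mathcal T$ is applied at the first time of $J_j$, this interval lies within distance $2T_k+2\le w_k$ of $I_{j-1}$, or of the cut if $j=1$. Every string of the vector then has $g_x\le0$ on the first $w_k$ sites of $I_j$, and $g_x\ge0$ on the last $w_k$ sites. By (2.6), $H_j$ acts as the identity on it. Inserting $H_1,\dots,H_M$ in turn proves (2.12).

Lemmas 2.6, 2.8 and 2.9 now give $\|\mathcal T[\chi_R^{\otimes4}]F\|\le e^{-\tau T/4}$. Thus (c) holds with $v_0=\tau/16$. □

**3. Application to entanglement growth.** Let $U_1,U_2,\dots$ be independent steps. Let $\psi_0=\bigotimes_x\phi_x$, where the $\phi_x\in\mathbf C^2$ are independent, possibly deterministic, unit vectors that are independent of the gates. We assume that, for some $p\in(0,1)$ and $K<\infty$,

$$\Big|\sum_{x\in I}\big(\mathbf E|\langle1|\phi_x\rangle|^2-p\big)\Big|\le K\qquad\text{for every interval }I.\tag{3.1}$$

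Put $\psi_t=U_t\cdots U_1\psi_0$, and let $\rho(t)$ be its reduced state on the negative sites.

The gates outside the backward light cones of the gates on $\{-1,0\}$ can be moved to the end of the circuit, where each acts on one side of the cut. Hence the nonzero spectrum of $\rho(t)$ is the same for all $L\ge2t$, and this defines it for the infinite chain. One gate per step crosses the cut, so $\rho(t)$ has rank at most $4^t$.

THEOREM 3.1. *Assume* (3.1). *There is $v=v(p)>0$ such that, for all sufficiently large $t$, with probability at least $1-t^{-2}$ the $\lfloor e^{vt}\rfloor$ largest eigenvalues of $\rho(t)$ have sum at most $t^{-2}$. Consequently, for every $\alpha\in[0,1]$, almost surely*

$$v\le\liminf_tt^{-1}S_\alpha(t)\le\limsup_tt^{-1}S_\alpha(t)\le\log4,$$

*and the same bounds hold for $\mathbf ES_\alpha(t)$.*

REMARK 3.2. 1. Condition (3.1) covers every periodic product state of density in $(0,1)$, including the Néel state, and every i.i.d. product state of such a density. Some homogeneity assumption is needed: for an initial domain wall, diffusive growth of $S_1$ is found in [17].

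2. The random states $\bigotimes_x2^{-1/2}(|0\rangle\pm|1\rangle)$ of [6] satisfy (3.1). For these states, Theorem 3.1 and the upper bound of [6] show that the order of growth changes exactly at $\alpha=1$.

3. On the event in the theorem, every unit vector of Schmidt rank at most $e^{vt}$ has squared overlap at most $t^{-2}$ with $\psi_t$. Thus matrix product approximations need exponentially large bond dimension.

4. The interaction enters through the phases $\exp(i\theta\eta_x\eta_y)$ in Lemma 2.3. They are unavailable for free fermion gates, for which the growth is diffusive [12].

5. Our constant $v$ is very small. We do not prove that $t^{-1}S_1(t)$ converges.

The proof requires two more lemmas. From now on, constants may also depend on $K$, the numbers $L,T$ and the functions $G,B$ are those of Theorem 2.1, and $n=2L$.

LEMMA 3.3. *Let $\mu_r(\eta)=\mathbf E|\langle\eta|\psi_r\rangle|^2$. For every $r\ge0$, every interval $I\subset\Lambda$ and every $a>0$,*

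$$\mu_r\{|\eta(I)-p|I||>K+a\}\le2\exp(-2a^2/|I|).$$

PROOF. The measure $\mu_0$ is a product measure. Averaging over a gate on $e$ replaces the current measure by the mean of itself and its image under the transposition of $e$.

Product measures are strongly Rayleigh, and this operation preserves the strong Rayleigh property [2]. Under such a measure the generating polynomial of $\eta(I)$ has only real zeros. Thus $\eta(I)$ is distributed as a sum of at most $|I|$ independent Bernoulli variables.

Consider the partial sums of the mean occupation numbers minus $p$. A gate replaces one of them by the average of its two neighbors, so their oscillation stays at most $K$. The mean of $\eta(I)$ is therefore within $K$ of $p|I|$, and Hoeffding's inequality applies. □

The norm of $\mathcal K$ is adapted to equilibrium, whereas $\psi_0$ is pure. We use the first $t-T$ steps to bridge this difference.

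Let $d=t^{1/10}$. Partition $\Lambda$ into blocks that are unions of even edges and have lengths in $[d,3d]$. Let $\Pi$ project onto the configurations satisfying

$$|\eta(I)-p|I||\le\sqrt d\,\log t\qquad\text{for every block }I.\tag{3.2}$$

Define $\psi'_0=\Pi\psi_0$ and $\psi'_r=\Pi U_r\psi'_{r-1}$, and put $\psi'=\psi'_{t-T}$.

LEMMA 3.4. *For all large $t$ and every $X\in\mathcal K$,*

$$|\mathbf E\langle\psi'\otimes\psi',X(\psi'\otimes\psi')\rangle|\le\exp(t^{0.97})\|X\| .$$

PROOF. Let $\omega_r=\mathbf E(|\psi'_r\rangle\langle\psi'_r|)^{\otimes2}$. It is positive and has trace at most $1$. Write $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and let $h=-p\log p-(1-p)\log(1-p)$.

By the adjoint of (2.2),

$$\|\omega_{r+1}\|_2\le\Big\|\prod_I\mathcal T_I^*\,\omega_r\Big\|_2,$$

the product being over the blocks. Decompose $\omega_r$ orthogonally by applying $1-E_I$ for the blocks in a set $\mathcal J$ and $E_I$ for the others. With $q=\lceil n/d^2\rceil$, (2.5) gives

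$$\|\omega_{r+1}\|_2^2\le e^{-q\kappa(3d)}\|\omega_r\|_2^2+\sum_{|\mathcal J|<q}\Big\|\prod_{I\notin\mathcal J}E_I\,\omega_r\Big\|_2^2.\tag{3.3}$$

Each operator in the last sum is positive and has trace at most $1$. It commutes with the two-copy representation of $\prod_{I\notin\mathcal J}\mathcal U_I$, and it is supported where (3.2) holds in both copies.

By Stirling's formula, every particle number permitted by (3.2) gives a sector of dimension at least $D_I=\exp(h|I|-C\sqrt d\log t)$. The irreducible components on the support therefore have dimension at least $\prod_{I\notin\mathcal J}D_I(D_I-1)/2$. Every nonzero eigenvalue has at least this multiplicity, so the reciprocal of this number bounds the squared Hilbert–Schmidt norm.

There are at most $(n+1)^q$ sets $\mathcal J$, each covering at most $3dq$ sites. Hence the sum in (3.3) is at most

$$\exp(-2hn+Cnd^{-1/2}\log t).$$

Moreover $(t-T)q\kappa(3d)\ge cnt^{1/10}$. Iterating (3.3) gives

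$$\|\omega_{t-T}\|_2^2\le\exp(-2hn+Cnd^{-1/2}\log t).$$

On the range of $\Pi$ we have $\sigma\ge\exp(-hn-Cnd^{-1/2}\log t)$. By the Cauchy–Schwarz inequality,

$$|\operatorname{Tr}(\omega_{t-T}X)|\le\|X\|\,\|(\sigma^{\otimes2})^{-1/2}\omega_{t-T}\|_2\le\exp(Cnd^{-1/2}\log t)\|X\| .$$

Since $nd^{-1/2}\le t^{0.96}$, the lemma follows. □

PROOF OF THEOREM 3.1. For a real function $\chi$ of configuration histories, define

$$U[\chi]=\sum_\gamma\chi(\gamma)\,U_t|\gamma_1\rangle\langle\gamma_1|U_{t-1}|\gamma_2\rangle\langle\gamma_2|\cdots U_{t-T+1}|\gamma_T\rangle\langle\gamma_T| .$$

Thus the index of a history runs backward from time $t$. By independence of the steps,

$$\mathbf E\big[(U[\chi]\otimes U[\chi])^*X(U[\chi]\otimes U[\chi])\big]=\mathcal T[\chi^{\otimes4}]X.\tag{3.4}$$

The operator $U[\chi]$ is independent of $\psi'$. We put $\tilde\psi=U[G-B]\psi'$.

(I) *The vector $\tilde\psi$ is close to $\psi_t$.* The vector $U[G]\psi'$ is obtained from $\psi_t$ by inserting at most $t+2$ diagonal projections between steps. By telescoping, its distance from $\psi_t$ is at most the sum of the norms $\|(1-P)\psi_r\|$, where $P$ is a projection inserted at time $r$.

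By Lemma 3.3, (3.2) and Theorem 2.1(a), each of these norms has second moment at most $\exp(-c\log^2t)$. Next, (3.4) with $X=1$, Lemma 3.4 and Theorem 2.1(b) give

$$\mathbf E\|U[B]\psi'\|^4\le\exp(t^{0.97}-t^{0.98}).$$

It follows that, for large $t$,

$$\mathbf E\|\psi_t-\tilde\psi\|\le t^{-8}.\tag{3.5}$$

(II) *The vector $\tilde\psi$ has small purity.* Let $\tilde\rho$ be its unnormalized reduced state on the negative sites. Then

$$\operatorname{Tr}\tilde\rho^2=\langle\tilde\psi\otimes\tilde\psi,F(\tilde\psi\otimes\tilde\psi)\rangle .$$

By (3.4), Lemma 3.4 and Theorem 2.1(c),

$$\mathbf E\operatorname{Tr}\tilde\rho^2\le\exp(t^{0.97}-v_0t).\tag{3.6}$$

(III) *The spectrum of $\rho(t)$.* By (3.5), (3.6) and Markov's inequality, with probability at least $1-t^{-2}$ we have both

$$\|\psi_t-\tilde\psi\|\le t^{-2}\qquad\text{and}\qquad\operatorname{Tr}\tilde\rho^2\le e^{-v_0t/2}.$$

Set $v=v_0/8$. On this event, every projection $P$ on the negative sites with rank at most $e^{vt}$ satisfies

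$$\|P\psi_t\|\le t^{-2}+\big(e^{vt}\operatorname{Tr}\tilde\rho^2\big)^{1/4}\le t^{-1}.$$

Taking for $P$ the projection onto the leading eigenvectors of $\rho(t)$ proves the first assertion.

Each of the remaining eigenvalues is at most $t^{-2}/\lfloor e^{vt}\rfloor\le e^{-vt}$, and their sum is at least $1-t^{-2}$. Hence $S_1(t)\ge(1-t^{-2})vt$ on this event. For $\alpha\in[0,1]$ we have $S_1(t)\le S_\alpha(t)\le t\log4$. The bounds in mean follow at once, and the almost sure bounds follow from the Borel–Cantelli lemma. □

The same estimate applies to the evolution operator $U(t)=U_t\cdots U_1$. Write its operator Schmidt decomposition across the cut as

$$U(t)=\sum_j\sqrt{a_j}\,A_j\otimes A'_j,$$

where both families are orthonormal for the normalized trace. The *operator entanglement* is $-\sum_ja_j\log a_j$.

THEOREM 3.5. *For all sufficiently large $t$, with probability at least $1-t^{-2}$, the $\lfloor e^{vt}\rfloor$ largest numbers $a_j$ have sum at most $t^{-2}$, where $v=v(1/2)$. In particular, the operator entanglement of $U(t)$ grows linearly almost surely.*

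PROOF. Take $p=\frac12$, and regard operators on $\mathcal H$ as vectors with the normalized Hilbert–Schmidt norm. Put $\tilde U=U[G-B]U(t-T)$.

The telescoping argument in (I) applies with $\mu_r$ replaced by the uniform measure. By (3.4), the expected fourth power of the norm of $U[B]U(t-T)$ is

$$\langle1,\mathcal T[B^{\otimes4}]1\rangle\le\exp(-t^{0.98}).$$

Thus (3.5) holds for $U(t)$ and $\tilde U$.

For any operator $O$ with Schmidt weights $\tilde a_j$, expanding the decomposition gives

$$\sum_j\tilde a_j^2=\langle F,(O\otimes O)^*F(O\otimes O)\rangle .$$

For $O=\tilde U$, the expectation of this quantity is

$$\langle F,\mathcal T^{t-T}\mathcal T[(G-B)^{\otimes4}]F\rangle\le e^{-v_0t}.$$

This replaces (3.6), and part (III) applies without change. □
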